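\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\half}{\frac{1}{2}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\shc}{\operatorname{shc}}
\newcommand{\thin}{\mathrm{thin}}
\newcommand{\fun}{\mathrm{fun}}
\newcommand{\wt}{\langle s\rangle}
\newcommand{\proofstart}{\noindent{\bf Proof.} }
\newcommand{\proofend}{\qed\medskip}

\title{Low eigenvalues determine a hyperbolic 2-orbifold
up to representation-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $A$ there is a cutoff $\Lambda$ such that
two compact hyperbolic $2$-orbifolds of area at most $A$
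whose Laplace eigenvalues agree up to $\Lambda$
are representation-equivalent.
Doyle and Rossetti reached this conclusion from the entire spectrum.
Buser and Courtois showed that a finite part of the spectrum suffices for
Riemann surfaces, given a lower bound $\varepsilon$ on the systole.
Our cutoff needs no such bound, and no bound on the orders of conepoints.
We also show that the \emph{number} of eigenvalues needed in a fixed genus
has order exactly $\log(1/\varepsilon)$.
This disproves the conjecture of Buser and Courtois that it is bounded.
\end{abstract}

\section{Statement}

Our orbifolds may be disconnected or non-orientable,
and may have conepoints, mirrors and corners.
`Eigenvalue' means eigenvalue of the Laplacian on functions,
always counted with multiplicity.

Doyle and Rossetti \cite{dr} proved that the full list of eigenvalues of a
compact hyperbolic $2$-orbifold is equivalent to the four kinds of geometric
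data listed below.
We will prove that an initial stretch of the list is enough,
and that where one may stop depends on nothing but the area.

\begin{theorem}\label{th:main}
For every $A$ there is a number $\Lambda(A)$ with the following property.
If two compact hyperbolic $2$-orbifolds of area at most $A$
have the same eigenvalues in $[0,\Lambda(A)]$,
then all their eigenvalues agree.
Consequently they have the same
\begin{enumerate}
\item area;
\item total length of mirrors;
\item number of conepoints of each order, a corner having weight $\half$;
\item number of closed geodesics of each length and orientability,
where a $k$-fold iterate has weight $\frac1k$
and a geodesic lying along a mirror is split evenly between the two
orientability classes.
\end{enumerate}
\end{theorem}

The new part is the first conclusion.
The passage from there to the geometric data is the theorem of \cite{dr},
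which we use and do not reprove.

The cutoff limits the size of the eigenvalues we inspect, not their number,
and it has to be that way.
Let $m(g,\varepsilon)$ be the least $m$ such that
any two closed orientable hyperbolic surfaces of genus $g$
and systole at least $\varepsilon$
whose first $m$ eigenvalues agree are isospectral.
Buser and Courtois \cite{bc} proved that $m(g,\varepsilon)$ is finite,
and conjectured that it can be bounded in terms of $g$ alone.

\begin{theorem}\label{th:count}
For every $g\geq2$ there is a constant $C_g$ such that
\[
\frac1{10}\log\frac1\varepsilon\leq m(g,\varepsilon)
\leq C_g\log\frac1\varepsilon,
\qquad 0<\varepsilon\leq\half .
\]
\end{theorem}

\section{Examples}\label{sec:ex}

Here we build, in every genus, pairs of surfaces that share a long initial
run of eigenvalues without being isospectral.
They prove the lower bound in Theorem~\ref{th:count}.
The two surfaces will be double covers of one orbifold,
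from which they inherit all their low eigenvalues.

Take $0<\ell\leq1$, and define $h$ by $\sinh^2h=\cosh(\ell/4)$.
Let $P$ be the pair of pants with cuffs of lengths $\ell,2h,2h$.
It has two commuting reflections,
whose product $\sigma$ is a half-turn exchanging the long cuffs.
The quotient by both reflections is a right-angled pentagon
with consecutive sides $\ell/4,\,b,\,h,\,h,\,b$.
One side of length $b$ is a seam from the short cuff to a long one,
and is fixed by the first reflection.
The other is fixed by the second reflection.

\begin{lemma}\label{lem:odd}
If $f\in H^1(P)$ is odd under $\sigma$,
then $\int|\nabla f|^2\geq0.9\int f^2$.
\end{lemma}

\proofstart
We may assume that $f$ is odd under one reflection and even under the other.
Then $f$ vanishes on one of the two sides of length $b$.
The pentagon is swept out by the perpendiculars to that side.
Distance from a line is convex, so the longest perpendicular ends at a vertex.
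Its length $R$ satisfies $\sinh R=\sinh h\cosh h<1.45$, so $R<1.2$.
Along each perpendicular, where the area element is a multiple of
$\cosh r\,dr$, Wirtinger's inequality gives
\[
\int f_r^2\cosh r\,dr\geq
\frac{(\pi/2.4)^2}{\cosh1.2}\int f^2\cosh r\,dr
\geq0.9\int f^2\cosh r\,dr .
\]
Now integrate along the side.
\proofend

The quotient $P/\sigma$ is an annulus with one conepoint of order $2$.
The image of the seam is the only shortest path between its two boundary
circles.
Glue $2g-2$ of these annuli into a ring $S$,
short boundary to short and long to long,
so that the seams line up to form a closed geodesic $\gamma_0$.
There are two homomorphisms from the orbifold fundamental group of $S$
to $\{\pm1\}$ that equal $-1$ on the short circles and around the conepoints,
and $+1$ on the long circles.
They differ on just those loops that go around the ring an odd number of times.
They define double covers $M$ and $\tilde M$ of $S$.
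Each is a surface of genus $g$ made of $2g-2$ copies of $P$,
and by the collar lemma each has systole $\ell$.

By Lemma~\ref{lem:odd}, the eigenvalues of either surface below $0.9$
are exactly those of $S$.
There are many of these, for a familiar reason \cite[Chapter 8]{buser}.
Let $r$ be distance from a short cuff,
on one side of its collar, which has width at least $\log(1/\ell)$.
The function $e^{-r/2}\sin(\pi r/10)$, restricted to $10k\leq r\leq10k+10$,
has Rayleigh quotient at most $2(\frac14+\frac{\pi^2}{100})<0.7$.
So $M$ and $\tilde M$ share their first
$\lfloor\frac1{10}\log(1/\ell)\rfloor$ eigenvalues.

A closed geodesic of $S$ that goes around the ring an odd number of times
crosses every annulus.
Up to orientation, the only such geodesic of length $(2g-2)b$ is therefore
$\gamma_0$.
It lifts to closed geodesics in one cover and not in the other,
while every other closed geodesic of this length behaves alike in both.
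So the weighted counts of geodesics of this length differ,
and by Huber's theorem \cite{huber} the spectra differ.
Taking $\ell=\varepsilon$ gives the lower bound in Theorem~\ref{th:count}.

\section{Background}

That the whole spectrum determines the geometric data is due to
Huber \cite{huber} for orientable surfaces,
to Dryden and Strohmaier \cite{ds} for orientable orbifolds,
and to Doyle and Rossetti \cite{verso,dr} in general.
Their conclusion does not extend to dimension $3$:
Bartel and Page \cite{bp} have found isospectral hyperbolic $3$-orbifolds
that are not representation-equivalent.

There are two known ways to get by with less of the spectrum.
One is to allow a few exceptions.
For manifolds, finitely many do no harm
(Bhagwat and Rajan \cite{br}; see also \cite{ps}),
nor do $o(\sqrt\lambda)$ exceptions below $\lambda$ (Kelmer \cite{kelmer}).
These results still use almost every eigenvalue.

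The other way, and the work closest to ours,
is the theorem of Buser and Courtois \cite{bc}.
It rests on two facts:
the resolvent depends analytically on the surface,
and the surfaces of genus $g$ and systole at least $\varepsilon$
form a compact family.
Dai and Wei \cite{dw} extended it to certain families of Einstein metrics.
Buser's version for lengths \cite[Theorem 10.1.4]{buser}
also depends on $\varepsilon$.
Parlier \cite{parlier} determines a length spectrum by a number of
adaptively chosen questions that depends only on the genus.

Without a bound on the systole we lose compactness,
and if we compactify we lose analyticity.
The limiting behavior of spectra and zeta functions under degeneration
has been worked out by Wolpert \cite{wolpert}, Hejhal \cite{hejhal}
and Schulze \cite{schulze} for short geodesics,
and by Garbin and Jorgenson \cite{gj} for sharp cones.
But to prove exact equality we need more than limits.
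We will use a gluing formula for determinants in the style of
Burghelea, Friedlander and Kappeler \cite{bfk},
and replace analyticity by multisummability.
The idea that multisummability together with blowing up yields finiteness
theorems is taken from van den Dries and Speissegger \cite{vds}.

\section{What we need from analysis}

We quote four results.
The first is Hironaka's theorem,
in the form that follows from \cite[Theorem 4.4 and Lemma 4.7]{bm}.

\begin{prop}[Hironaka]\label{prop:hir}
Given finitely many non-zero real-analytic germs $f_i$ at $0\in\R^N$
and a sequence $p_n\to0$, we can pass to a subsequence and find
an analytic germ $\Pi:(\R^N,0)\to(\R^N,0)$
and points $y_n\to0$ in $[0,\infty)^N$ such that
$\Pi(y_n)=p_n$, each $f_i\circ\Pi$ is a monomial times a unit,
and these monomials are totally ordered by divisibility.
\end{prop}

Call a function on a sector with vertex $0$ \emph{$d$-small} if on each
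closed subsector it is $O(\exp(-c|\tau|^{-d}))$ for some $c>0$.
A \emph{cochain} over a closed set of directions
is a finite family of bounded holomorphic functions
on small open sectors covering those directions.
Its \emph{jumps} are the differences on overlaps.
For the next result see \cite{mr} or \cite[Chapters 6 and 7]{lr}.

\begin{prop}\label{prop:sum}
\begin{enumerate}
\item[(a)] (Ramis--Sibuya.)
If a cochain over the whole circle has $d$-small jumps,
its members have a common asymptotic power series,
which may be differentiated termwise.
If the series is zero, the members are $d$-small.
\item[(b)] (Relative Watson lemma.)
Suppose a cochain over an arc longer than $\pi/d$ has $d$-small members.
If its jumps are $d'$-small, where $d'>d$, then so are its members.
If its jumps vanish, then so do its members.
\end{enumerate}
\end{prop}

Part (a) comes from the Cauchy--Heine integral,
and holds equally for functions with values in a Banach space.

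\begin{prop}[Levinson {\cite[VII.D]{koosis}}]\label{prop:lev}
Let $f$ be holomorphic on a disk centered on the line $\re s=\half$,
with $|f(s)|\leq\exp(C/|\re s-\half|)$.
Then on any smaller concentric disk
$|f|$ has a bound depending only on $C$ and the radii.
\end{prop}

\begin{prop}[Gohberg--Sigal \cite{gs}]\label{prop:gs}
A meromorphic family of Fredholm operators,
with principal parts of finite rank and invertible off a discrete set,
has an integer \emph{order} at each point.
The order is zero where the family is holomorphic and invertible.
It is additive over products,
and over the diagonal blocks of a block triangular family.
For the identity plus a trace class family,
it is the order of the determinant.
\end{prop}

\section{Outline}

Suppose that $M_n$ and $\tilde M_n$ have bounded area
and are not isospectral, but agree up to $\Lambda_n\to\infty$.
Write $\lambda=s(1-s)$.
We attach to each orbifold a determinant $F(s)$ vanishing at its eigenvalues.
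The logarithm of $F/\tilde F$, suitably normalized,
is then holomorphic on larger and larger disks.
We want to divide it by its true size $\delta_n$,
pass to a non-zero entire limit, and contradict a Liouville theorem.
The difficulty is that $\delta_n$ may tend to zero arbitrarily fast,
so that no error term can be neglected.

If $F$ were analytic in finitely many parameters,
Hironaka's theorem would supply $\delta_n$.
But a thin part of size $\ell$ enters $F$ in three non-analytic ways:
through $z=\ell^{2s-1}$, through $q=e^{-2\pi^2/\ell}$,
and through divergent power series in $\ell$.
We make $z$ and $q$ into independent variables.
As for the series, they converge when $s$ is an integer,
and a theorem of Carlson's type says that the integers see everything.
So we define $\delta_n$ using integer $s$ only,
deduce that it divides formally for every $s$,
and use multisummability to show that it really divides.

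\section{Details}

The positive constants $c$ and $C$ change from line to line.
Unless we say otherwise, $\re s>\frac14$.

\subsection*{Thick and thin}

The metric
\begin{equation}\label{eq:model}
\rho(t)\,(dt^2+d\theta^2),\qquad
\rho(t)=\frac{a^2}{\sinh^2at},\qquad t>0,\quad\theta\in\R/\Z,
\end{equation}
is a cone of angle $\ell$ when $a=\ell$, and a cusp when $a=0$.
When $a=i\ell$ and $t<\pi/\ell$
it is the cylinder around a closed geodesic of length $\ell$.
Fix a large $T$.
A \emph{thin part of size $\ell$} is the region $t\geq T$ of the cone,
or $T\leq t\leq\pi/\ell-T$ of the cylinder,
divided by a finite group of isometries that contains no non-trivial rotation
$\theta\mapsto\theta+c$.
Up to the choice of origin for $\theta$ there are finitely many such groups,
so finitely many \emph{types} of thin part.
At the far end of a cylinder we rename $\pi/\ell-t$ as $t$.

\begin{lemma}\label{lem:family}
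Let $M_n$ be compact hyperbolic $2$-orbifolds of bounded area.
After passing to a subsequence, there are a compact orbifold $K$ with boundary,
measurable metrics $g_p$ on $K$ for $p$ near $0\in\R^N$,
and points $p_n\to0$, such that:
\begin{enumerate}
\item[(a)] $g_0$ is smooth, and $p\mapsto g_p$ is real-analytic in the
$L^\infty$ norm;
\item[(b)] $M_n$ is obtained from $(K,g_{p_n})$ by gluing in thin parts $e$
of fixed types, whose sizes $\ell_e$ are among the coordinates of $p_n$;
\item[(c)] next to $e$, $K$ has bands $T-1\leq t\leq T$ on which $g_p$ is
\eqref{eq:model}, with $a=a_e$ equal to $\ell_e$ or $i\ell_e$.
\end{enumerate}
\end{lemma}

\proofstart
By the Margulis lemma, for a suitable universal $T$ the regions $t\geq T-4$
around sufficiently short axes and sufficiently sharp conepoints or corners
embed disjointly.
Each has area bounded below, as does each component of $M_n$.
So we may assume that their number and types are constant,
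and that their sizes converge.
Cut out the thin parts whose sizes tend to $0$.
What is left, $K_n$, has bounded area, bounded isotropy groups,
and translation lengths bounded below,
so its components have bounded diameter.
Pass to a geometric limit (cf.\ \cite{ceg}).
We get diffeomorphisms $f_n:K\to K_n$,
equal to the identity in the coordinates $(t,\theta)$ for $t\geq T-3$,
along which the metrics converge smoothly to a hyperbolic metric $g_0$.

To get down to finitely many parameters,
cover the complement of $\{t>T-2\}$ by a fine geodesic triangulation
having the singular set as a subcomplex.
Straighten $f_n$ on each triangle,
keeping its values at the vertices and using barycentric coordinates in the
hyperboloid model.
Across $T-\frac52\leq t\leq T-2$, interpolate back to the identity
in the coordinates $(t,\theta)$, using a fixed cutoff.
For large $n$ the new maps are bi-Lipschitz homeomorphisms.
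On a triangle inside $\{t>T-3\}$ the pulled-back metric depends only on
$a_e^2$.
On any other triangle it depends only on the side lengths of the image.
In both cases the dependence is analytic, and the limiting values give $g_0$.
Let $p$ consist of the $\ell_e$
and the deviations of the side lengths from their limits.
\proofend

Let $\partial K$ be the boundary along which the thin parts are glued.
Choose an orthonormal basis of \emph{modes} $\phi_j$ for
$L^2(\partial K,d\theta)$, each belonging to one thin part,
with $\phi_j''=-\nu_j^2\phi_j$ and $\nu_j\in\{0,2\pi,4\pi,\ldots\}$.
Each frequency occurs a bounded number of times.
The reflection $t\mapsto\pi/\ell-t$ commutes with all isometries of the
cylinder, so we can require the modes of a cylinder to have a definite parity
$\epsilon_j=\pm1$ under it.
For the modes of a cone put $\epsilon_j=0$.
We drop the subscript $j$ when we can.

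\subsection*{Separating variables}

The function $u(t)\phi_j$ satisfies the eigenvalue equation when
\begin{equation}\label{eq:ode}
u''=(\nu^2-\lambda\rho)u .
\end{equation}
It extends over the thin part when $u$ is bounded, for a cone,
or has parity $\epsilon_j$, for a cylinder.
We need a formula for this \emph{inner solution} $w_j$.

First let $\nu>0$. Put $k=(\cosh a\xi-\cosh at)/(a\sinh at)$ and
\[
U=\frac{\nu^s}{\Gamma(s)}\int_{-t}^te^{-\nu\xi}(-k)^{s-1}\,d\xi,
\qquad
V=\frac{\nu^s}{\Gamma(s)}\int_t^\infty e^{-\nu\xi}k^{s-1}\,d\xi .
\]
Here $U$ is holomorphic in $a$ near $0$.
For $V$ we take $|\arg a|<\pi$ and go to infinity in the direction
$-\half\arg a$; the integral converges when $|as|/\nu$ is small.
Both functions solve \eqref{eq:ode},
because $k_t^2-k_\xi^2=\rho k^2$ and $k_{tt}-k_{\xi\xi}=2\rho k$.
(Integrate by parts for $\re s>3$ and continue.)
With $\mu=\nu/a$, the substitution $y=1-e^{-a(\xi-t)}$ turns $V$ into
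Euler's integral:
\[
V=\frac{\mu^s\,\Gamma(\mu+1-s)}{\Gamma(\mu+1)}\,e^{-\nu t}\,
{}_2F_1\Bigl(s,1-s;\mu+1;\frac{1-\coth at}2\Bigr).
\]
This continues $V$ meromorphically in $s$. Letting $t\to0$, we find
\[
U'V-UV'=2\nu W,\qquad
W=\mu^{2s-1}\frac{\Gamma(\mu+1-s)}{\Gamma(\mu+s)} .
\]
Note that $W(s)W(1-s)=1$,
and that $V/\sqrt W$ is invariant under $s\mapsto1-s$.

When $a=i\ell$, shifting $\xi$ by $\pi/\ell$
and passing below the branch point $\xi=t$ gives
\[
V(\pi/\ell-t)=e^{-\pi\nu/\ell}\bigl(U(t)-\omega V(t)\bigr),
\qquad\omega=e^{i\pi s}.
\]
Put $q=e^{-2\pi^2/\ell}$, $q_j=\epsilon_jq^{\nu_j/2\pi}$
and $x=a\coth aT$. For cones and cylinders alike we can then take
\[
w_j=\frac{e^{\nu T+\lambda x/2\nu}}{2\nu\sqrt W}
\bigl((1-\omega q_j)V+q_jU\bigr).
\]

For $\nu=0$, let $U$ and $V$ be the Frobenius solutions with leading terms
$t^s$ and $t^{1-s}$.
Then $U'V-UV'=2s-1$, and $U$ is a multiple of $\int_{-t}^t(-k)^{s-1}d\xi$.
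The inner solutions for $\epsilon=0,1,-1$ are the Legendre function
$P_{s-1}(\coth\ell t)$ and, with $y=\cot\ell t$, the functions
${}_2F_1(\frac s2,\frac{1-s}2;\half;-y^2)$ and
$y\,{}_2F_1(\frac{1+s}2,1-\frac s2;\frac32;-y^2)$.
Up to numerical factors, the connection formulas at infinity give
\[
w_j=\ell^{1-s}\alpha(s)\bigl(V+z_j\,\gamma(s)\,r(\omega)\,U\bigr),
\qquad z_j=\ell^{2s-1},\qquad
\gamma(s)=\frac{2^{1-2s}\,\Gamma(s)^2}{\Gamma(s-\half)\Gamma(s+\half)},
\]
where
\[
\begin{array}{c|ccc}
\epsilon&0&1&-1\\ \hline
\alpha(s)/\Gamma(s-\half)&2^s/\Gamma(s)&\Gamma(\frac s2)^{-2}
&\Gamma(\frac{s+1}2)^{-2}\\[2pt]
r(\omega)&\tan\pi s&\sec\pi s+1&\sec\pi s-1 .
\end{array}
\]
We regard $r$ as a rational function of $\omega$, with poles at $\pm i$.

Call a Banach-valued function $Z(a)$ \emph{admissible} if,
for each $\vartheta<\pi$, it is holomorphic and bounded on a small sector
$|\arg a|<\vartheta$,
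and has a holomorphic and bounded \emph{companion} on the opposite sector,
the two differing by a $1$-small function on the overlap.
By Proposition~\ref{prop:sum}(a), $Z$ is then smooth up to $a=0$,
and its derivatives are admissible.

\begin{lemma}\label{lem:UV}
\begin{enumerate}
\item[(a)] For $a$ in a fixed small disk, $T-1\leq t\leq T$,
and $\nu\geq C|s|^2$,
\[
U(t)=\exp\Bigl(\nu t+\frac{\lambda a\coth at}{2\nu}
+O(|s|^4/\nu^2)\Bigr).
\]
\item[(b)] The sequences $(e^{\nu T}V(T))$ and $(\nu^2\log W)$,
indexed by $\nu=2\pi,4\pi,\ldots$, are admissible with values in the space of
bounded sequences, locally uniformly in $s$.
When $s$ is an integer they are holomorphic at $a=0$.
\end{enumerate}
\end{lemma}

\proofstart
With $\shc y=(\sinh y)/y$, we have $k=\eta\psi(\eta)$ at $\xi=t+\eta$, where
\[
\psi(\eta)=\Bigl(1+\frac\eta{2t}\Bigr)
\frac{\shc(a\eta/2)\,\shc(at+a\eta/2)}{\shc(at)}
=1+\frac{a\coth at}2\,\eta+\cdots .
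\]
So $e^{-\nu t}U$ and $e^{\nu t}V$ are the integrals of
$\psi(-\eta)^{s-1}$ over $[0,2t]$, and of $\psi(\eta)^{s-1}$ over a ray,
against $\nu^se^{-\nu\eta}\eta^{s-1}d\eta/\Gamma(s)$.

(a) The range $[t,2t]$ contributes $O(e^{-\nu t/2})$.
Replace $\psi(-\eta)^{s-1}$ by $0$ for $\eta>t$,
and expand it to $m=\lceil|s|\rceil+2$ terms.
By Cauchy's estimate on $|\eta|=c/|s|$,
the $l$th coefficient is $O((C|s|)^l)$,
and the remainder is $O((C|s|\eta)^me^{C|s|\eta})$ for all $\eta>0$.
The first two terms integrate to $1+\lambda a\coth(at)/2\nu$,
and the $l$th to $O((C|s|^2/\nu)^l)$.
Since $\Gamma(\re s)/|\Gamma(s)|\leq e^{C|s|}\leq C^m$,
the remainder integrates to $O((C|s|^2/\nu)^m)$.

(b) On the ray,
$|\log\psi(\eta)|\leq C\log(2+|\eta|)+C|a\eta|$.
So $e^{\nu T}V$ is bounded, locally uniformly in $s$,
as soon as $|a|/\nu$ is small.
For a companion, replace $a$ by $-a$.
This changes the ray but not the integrand,
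which is holomorphic for $\re\eta>0$, $|\eta|\leq1/|a|$.
By Cauchy's theorem the difference is $O(e^{-c\nu/|a|})$.
Likewise Stirling's formula gives $\log W=O(\mu^{-2})$,
and the reflection formula shows that replacing $a$ by $-a$
changes $\log W$ by $O(e^{-c\nu/|a|})$.
When $s$ is an integer the integrand is entire,
and $W$ is an even rational function of $\mu$.
Then both differences vanish, and the singularity at $a=0$ is removable.
\proofend

\subsection*{The determinant}

From now on $U,V,w$ and their derivatives are evaluated at $t=T$.
Let $N_K:H^{1/2}(\partial K)\to H^{-1/2}(\partial K)$
be the Dirichlet-to-Neumann map for the eigenvalue equation on $(K,g_p)$,
with $\partial_t$ as normal derivative.
The corresponding maps for the thin parts,
and for the \emph{funnels} $0<t\leq T$ of \eqref{eq:model}, are
$N_\thin=\diag(-w_j'/w_j)$ and $N_\fun=\diag(U_j'/U_j)$.
The operator $G=(N_\fun+N_\thin)^{-1}$ is diagonal, with entries
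\begin{equation}\label{eq:G}
G_j=\frac1{2\nu W}\Bigl(UV+\frac{q_j}{1-\omega q_j}U^2\Bigr)
\quad(\nu>0),\qquad
G_j=\frac{UV+z_j\gamma\,r\,U^2}{2s-1}\quad(\nu=0).
\end{equation}
For small $q$ these are $O(1/\nu_j)$,
so $G$ maps $H^{-1/2}$ to $H^{1/2}$.
Put $X=(N_K-N_\fun)G$.

To see that $X$ is of trace class, let $P_K$ and $P_\fun$ take boundary values
to the values along $t=T-1$ of the solutions in $K$ and in the funnels.
Let $Y_j$ solve \eqref{eq:ode} with $Y_j(T)=0$, $Y_j'(T)=1$.
The difference of the two solutions vanishes at $T$,
so in each mode it is a multiple of $Y_j$. Hence
\begin{equation}\label{eq:B}
N_K-N_\fun=B\,(P_K-P_\fun),\qquad B=\diag(1/Y_j(T-1)).
\end{equation}
If $\re(\nu_j^2-\lambda\rho)\geq\kappa^2$ on the band,
then $|Y_j|''\geq\kappa^2|Y_j|$, and so
\begin{equation}\label{eq:kato}
|B_j|\leq\kappa/\sinh\kappa .
\end{equation}
In particular the $B_j$ decay exponentially once $\nu_j\geq C|s|$.

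Let $\Delta_K$ be the Dirichlet Laplacian of $(K,g_p)$.
Then $(\Delta_K+1)^{-1}$ is a Hilbert--Schmidt operator on the fixed space
$H^1_0(K)$, holomorphic in $p$.
Put $D=\det_2(1-(\lambda+1)(\Delta_K+1)^{-1})$
and $\hat U_j=e^{-\nu T-\lambda x/2\nu}U_j$, and define
\begin{equation}\label{eq:F}
F=D\cdot\prod_{\nu_j=0}\frac{(2s-1)\alpha_j(s)}{U_j}
\cdot\prod_{\nu_j>0}\frac{(1-\omega q_j)\sqrt{W_j}}{\hat U_j}
\cdot\det(1+X).
\end{equation}
The factors of the infinite product are $1+O(\nu_j^{-2})$.

\begin{lemma}\label{lem:zeros}
Let $p=p_n$ with $n$ large.
On the region where $\frac14<\re s<1$,
or $\re s>\frac14$ and $|s|<1/\max\ell_e$,
the function $F\prod_{\nu_j=0}\ell_j^{1-s}$ is a holomorphic function of
$\lambda$.
Its order at $\lambda$ is the multiplicity of $\lambda$ as an eigenvalue of
$M_n$.
\end{lemma}

\proofstart
The zeros and poles of $W_j$ and $1-\omega q_j$ lie outside this region.
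So there each $w_j$ is a non-zero solution of \eqref{eq:ode},
holomorphic in $s$ and invariant under $s\mapsto1-s$.
We have
\[
(N_K+N_\thin)\diag(w_j)=(1+X)\diag(w_j/G_j),
\]
and $w_j/G_j$ is the $j$th factor in \eqref{eq:F},
times $\ell_j^{1-s}$ if $\nu_j=0$.
So our function is $D$ times the determinant of the left side,
which depends only on $\lambda$.

Let $m_K$ and $m_\thin$ be the Dirichlet multiplicities of $\lambda$.
Then $D$ has order $m_K$.
By Sturm--Liouville theory the zeros of each $w_j(T)$ are simple,
so $\diag(w_j)$ has order $m_\thin$.
Finally consider $\Delta-\lambda:H^1(M_n)\to H^{-1}(M_n)$,
whose order is the multiplicity $m$ we want.
Eliminating the block of functions that vanish on $\partial K$
leaves the Schur complement $N_K+N_\thin$.
By Proposition~\ref{prop:gs} this has order $m-m_K-m_\thin$,
and the three orders add up to $m$.
\proofend

\subsection*{Freeing the variables}

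Formulas \eqref{eq:G} and \eqref{eq:F} still make sense if we treat
$\omega$, the $z_j$, and the $q$ of each cylinder as independent variables.
We do so, and we add the $q$'s to the coordinates of $p$.
We still have $p_n\to0$.
The \emph{true values} are $p=p_n$, $\omega=e^{i\pi s}$, $z_j=\ell_j^{2s-1}$.
Each $z_j$ enters $X$ through an operator of rank one, so
\[
F=F_0(s,\omega;p)\,Q(s,\omega;p,z),
\]
where $Q$ is a polynomial in $z$ with constant term $1$.
When $p=0$, $z=0$ and $\re s>\half$,
our operators are those of the orbifold $M_\infty$
obtained by attaching cusps to $(K,g_0)$.

Call a function of $p$ \emph{tame} if it has the form
$\Phi(p,Z_1(a_{e_1}),\ldots,Z_m(a_{e_m}))$,
with each $Z_i$ admissible
and $\Phi$ holomorphic near $(0,Z_1(0),\ldots,Z_m(0))$.
A tame function is smooth for small real $p$ with all $\ell_e\geq0$,
so it has a Taylor series at $0$, which need not converge.

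\begin{lemma}\label{lem:tame}
There is a discrete subset $E$ of $\{\re s>\frac14\}$,
containing $\half,\frac32,\ldots$ and no other point with $\re s>1$,
such that the following holds for $s\notin E$ and $\omega\neq0,\pm i$.
The function $F_0$ and the coefficients of $Q$ are tame,
holomorphically and locally uniformly in $(s,\omega)$,
and $F_0\neq0$ at $p=0$.
If $s\geq2$ is an integer, they are analytic at $p=0$.
\end{lemma}

\proofstart
Besides $\half,\frac32,\ldots$, put into $E$ the zeros of
$D$, $U_j$, $Y_j(T-1)$ and $\det(1+X)$ at $p=z=0$.
On a compact set of $s$ only finitely many $j$ contribute.
A zero with $\re s>1$ would make $\lambda\notin[0,\infty)$ an eigenvalue
of $K$, a funnel, a band, or $M_\infty$, which is impossible.
Off $E$, Lemma~\ref{lem:UV}(a) and \eqref{eq:G}--\eqref{eq:F}
exhibit $F$ as a holomorphic function of $p$
and of the sequences in Lemma~\ref{lem:UV}(b).
\proofend

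Next we need to know how the Taylor coefficients grow with $s$.
Put $\wt=|s|+(\re s-\half)^{-1}$.
Call a function \emph{moderate} if it is holomorphic
and bounded by a power of $\wt$
on some region $\Omega=\{\re s>\half,\ |s|>C\}$.
Let $\mathcal C$ be the algebra of finite sums of terms
\begin{equation}\label{eq:class}
R(\omega)\,e^{bs}\,\Gamma(s+\tfrac12)^{-2l}\,\mathcal A(s),
\end{equation}
with $R$ rational, $b$ real, $l\geq0$ an integer, and $\mathcal A$ moderate.

\begin{lemma}\label{lem:coef}
The Taylor coefficients at $p=0$ of $\log F_0$,
and of the coefficients of $Q$, belong to $\mathcal C$.
Those of $\log F_0$ have the form
\begin{equation}\label{eq:shape}
\mathcal P(s)+\mathcal A(s)+R(\omega)+\mathcal S(s,\omega),
\end{equation}
where $\mathcal P$ is an odd polynomial in $s-\half$;
$\mathcal A$ is moderate, and is $O(s^4)$ for real $s\to+\infty$;
$R$ is a polynomial with $R(0)=0$;
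and $\mathcal S$ is a sum of terms \eqref{eq:class}
that have $l\geq1$ and are polynomial in $\omega$.
\end{lemma}

\proofstart
On $\Omega$ the distance from $\lambda$ to $[0,\infty)$ is at least
$\wt^{-2}$.
So the resolvent of any non-negative self-adjoint Laplacian is moderate
as a map $H^{-1}\to H^1$.
Apply this at $p=z=0$ to $M_\infty$, to the complete cusps $0<t<\infty$,
and to the Dirichlet problems on $K$, the bands, the funnels,
and the cusps $t\geq T$.
We find that $N_K$, $N_\fun$, $N_\thin$, $P_K$, $P_\fun$, $G$ and
\[
(1+X)^{-1}=(N_\fun+N_\thin)(N_K+N_\thin)^{-1}
\]
are moderate, as are the $B_j/(1+\nu_j)$, uniformly in $j$.
For $K$, the bands and the funnels, the quadratic forms are holomorphic in $p$.
By a Neumann series their bounds persist for complex $|p|\leq\wt^{-C}$.
For real $s\geq2$ these three problems are coercive for all $p$ in a fixed
complex ball.
Now take the factors of \eqref{eq:F} in turn.

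\emph{The factors $D$ and $U$.}
Let $f$ be either $D$ or $\prod_{\nu_j=0}U_j\prod_{\nu_j>0}\hat U_j$.
Then $f$ has no zeros on the balls just described, and
\[
|f|\leq e^{C|s|^4},\qquad
f|_{p=0}\geq e^{-Cs^4}\quad\mbox{for real }s\geq2 .
\]
For $D$ these are the usual bounds on $\det_2$.
For the product, use Lemma~\ref{lem:UV}(a) when $\nu_j\geq C|s|^2$.
Each of the other $O(|s|^2)$ factors obeys the same bounds with exponent $2$
in place of $4$, by the integral defining $U$.
The Borel--Carath\'eodory inequality, applied along a chain of
$O(\log\wt)$ disks in $\Omega$, shows that $\log f|_{p=0}$ is moderate.
Applied in the variable $p$, it then shows that every Taylor coefficient of
$\log f$ is moderate, and is $O(s^4)$ for real $s$.
These go into $\mathcal A$. So does $\log((2s-1)\alpha_j(s))$.

\emph{The factors $W$ and $1-\omega q_j$.}
By Stirling's series, the Taylor coefficients of $\sum\log W_j$
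are polynomials in $s$.
They are odd in $s-\half$ because $W(s)W(1-s)=1$.
They give $\mathcal P$, and $\sum\log(1-\omega q_j)$ gives $R$.

\emph{The factor $\det(1+X)$.}
By \eqref{eq:B}, \eqref{eq:kato} and Cauchy's estimates,
the Taylor coefficients of $N_K-N_\fun$ are moderate in trace norm.
For real $s$ they are $O(e^{-cs})$,
since we can then take $\kappa=c(s+\nu_j)$.

As for $G$, write $U_s,V_s$ for the solutions at $a=0$, and let $\nu>0$.
Each Taylor coefficient of $k^{s-1}$ in $a$ is $k_0^{s-1}$ times a polynomial
in $s$ and $k_0=(\xi^2-T^2)/2T$.
So each Taylor coefficient of $U$ is a finite combination of
$U_s,U_{s+1},\ldots$, with coefficients polynomial in $s$ and $1/\nu$,
and likewise for $V$.
Now $U_s=\sqrt{2\pi\nu t}\,I_{s-1/2}(\nu t)$ and
$V_s=\sqrt{2\nu t/\pi}\,K_{s-1/2}(\nu t)$, so
\[
\nu U_{s+1}=U_s'-\frac sTU_s,\qquad \nu V_{s+1}=-V_s'+\frac sTV_s .
\]
The bounds on $N_\fun$ and $N_\thin$ make
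$U_{s+1}/U_s$ and $V_{s+1}/V_s$ moderate, uniformly in $\nu$.
Thus each Taylor coefficient of $U$ or $V$ is $U_s$ or $V_s$
times a uniformly moderate function.
The same is true for $\nu=0$,
where the Frobenius coefficients are rational in $s$.
By \eqref{eq:G}, the Taylor coefficients of $G$ in $(p,z)$
that involve no $q$ or $z$ are moderate.
Any other coefficient has finitely many non-zero entries.
Each entry is $U_s^2$ times a moderate function times a rational function of
$\omega$, the last being a polynomial when $\nu>0$.
And $U_s^2$ is $T^{2s}$ if $\nu=0$,
and $(\nu T/2)^{2s}\,\Gamma(s+\half)^{-2}$ times a bounded function if $\nu>0$.

The constant term of $\log\det(1+X)$ is moderate,
by Borel--Carath\'eodory again.
Its other Taylor coefficients in $(p,z)$ are finite sums of traces of products
of $(1+X)^{-1}$ and Taylor coefficients of $X$.
So they lie in $\mathcal C$, and exponentiating gives the claim about $Q$.
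The coefficients involving no $q$ or $z$ are moderate
and bounded for large real $s$, and go into $\mathcal A$.
Those involving some $q$ but no $z$ make up $\mathcal S$.
\proofend

\subsection*{Three vanishing lemmas}

The first is a variant of Carlson's theorem.

\begin{lemma}\label{lem:carlson}
Let $H\in\mathcal C$.
If $H(m,\omega)=0$ for all large integers $m$ and all but finitely many
$\omega$, or if $H(s,e^{i\pi s})=0$ identically, then $H=0$.
\end{lemma}

\proofstart
In either case there are infinitely many $\omega$ for which $H(\cdot,\omega)$
vanishes along some real progression $s_0,s_0+2,\ldots$.
Since $H$ is rational in $\omega$,
it is enough to show that $H(\cdot,\omega)=0$ for these.
Write $H(s,\omega)=\sum_l\Gamma(s+\half)^{-2l}f_l(s)$,
where $|f_l|\leq|s|^Ce^{C\re s}$ on a right half-plane.
Suppose $f_l$ is the first non-zero term.
Then $f_l(s_0+2m)$ decays faster than any exponential.
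After increasing $s_0$, the function
$f(s)=f_l(s_0+2s)e^{-2Cs}(1+s)^{-C-1}$ is in the Hardy space of $\re s>-\half$.
By Paley--Wiener, $f(s)=\int_0^1y^s\varphi(y)\,dy$ with $\varphi\in L^2$.
The Cauchy transform $\sum_mf(m)\zeta^{-m-1}$ of $\varphi$
is holomorphic for all $\zeta\neq0$.
So it has no jump across $(0,1)$, and $\varphi=0$, a contradiction.
\proofend

\begin{lemma}\label{lem:divide}
Let $f$ be tame, and let $\Pi$ be an analytic germ with $\Pi(0)=0$ such that
each $\ell_e\circ\Pi$ is a monomial times a positive unit.
If the Taylor series of $f\circ\Pi$ is divisible by a monomial $y^\beta$,
then near $0$ in $[0,\infty)^N$ the function $f\circ\Pi$ is $y^\beta$ times a
continuous function.
If the series is zero, then so is the function.
Both statements hold locally uniformly in auxiliary parameters.
\end{lemma}

\proofstart
For the first claim it suffices, by Taylor's formula, to show that
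$\partial_{y_i}^l(f\circ\Pi)$ vanishes on the face $y_i=0$ for $l<\beta_i$.
Restrict it to a ray $y=\tau y_0$ in that face.
For the second claim, restrict $f\circ\Pi$ itself to any ray in the orthant.
Either way we get a function $\varphi(\tau)$ with zero Taylor series,
analytic for $\tau>0$,
and we must show that it vanishes for small $\tau$.

Now $\varphi$ is a holomorphic function of $\tau$
and of admissible functions $Z_i(a_{e_i}(\tau))$.
Each $a_e(\tau)$ either vanishes identically, and can be ignored,
or is asymptotic to $c_e\tau^d$ with $\arg c_e\in\{0,\frac\pi2\}$.
Call $d$ its level, and let $d_1<\cdots<d_m$ be the levels that occur.
(If there are none, $\varphi$ is analytic at $0$ and we are done.)
Take $\vartheta=0.9\pi$.
On any narrow sector of $\tau$ we can form a \emph{determination} of $\varphi$
by using, for each $i$, either $Z_i$ or its companion.
The determinations form a cochain over the circle with $d_1$-small jumps.
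By Proposition~\ref{prop:sum}(a) they are all $d_1$-small.

Let $I_l$ be the arc $-0.8\pi\leq d_l\arg\tau\leq0.3\pi$.
These arcs are nested, and $I_l$ is longer than $\pi/d_l$.
Over $I_l$ we can do without companions at all levels up to $d_l$.
The determinations that do so form a cochain over $I_l$,
with $d_{l+1}$-small jumps if $l<m$, and no jumps if $l=m$.
Applying Proposition~\ref{prop:sum}(b) for $l=1,\ldots,m$ in turn,
we conclude that $\varphi=0$.
\proofend

\begin{lemma}\label{lem:liouville}
Let $H$ have the form \eqref{eq:shape}, and put $h(s)=H(s,e^{i\pi s})$.
If the fifth derivative of $h$ extends to an entire function
that is odd in $s-\half$, then $h$ is a polynomial of degree at most $4$.
\end{lemma}

\proofstart
Let $f=h^{(5)}$. On $\Omega$ we have $|f|\leq\wt^Ce^{C|s|}$.
By oddness and Proposition~\ref{prop:lev}, $f$ is of exponential type.
In closed subsectors of the right half-plane, $\mathcal S(s,e^{i\pi s})$
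and its derivatives tend to $0$, so
\[
f(s)=\frac{d^5}{ds^5}R(e^{i\pi s})+O(|s|^C).
\]
Suppose $R$ has degree $m\geq1$.
Then the Phragm\'en--Lindel\"of indicator of $f$ equals $m\pi|\sin\theta|$
for $-\frac\pi2<\theta<0$, and is at most $0$ for $0<\theta<\frac\pi2$.
This is impossible, because the indicator is continuous,
and by oddness it takes the same value at $\pm\frac\pi2$.
So $R=0$.
Then $f$ grows polynomially on the four diagonal rays from $\half$,
and by Phragm\'en--Lindel\"of it is a polynomial. Hence so is $h$.
The odd part of $h$ about $\half$ has degree at most $4$ because $f$ is odd.
The even part has degree at most $4$
because $h-\mathcal P=O(s^4)$ for real $s\to+\infty$.
\proofend

\noindent{\bf Completion of the proof of Theorem \ref{th:main}.}
If the theorem fails, there are non-isospectral pairs $M_n,\tilde M_n$
of area at most $A$ whose eigenvalues agree up to $\Lambda_n\to\infty$.
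Apply Lemma~\ref{lem:family} to both sequences,
and merge their parameters into a single $p$.
We get $F=F_0Q$ and $\tilde F=\tilde F_0\tilde Q$,
and we let $E$ be the union of the two exceptional sets.

\emph{Step 1: The discrepancies.}
Put
\[
\Psi_0(s,\omega;p)=\log(F_0/\tilde F_0)-J(s;p),
\]
where the logarithm is continued from $\re s>1$,
and $J$ is the polynomial in $s$ of degree at most $4$
that makes $\Psi_0$ vanish when $\omega=1$ and $s=2,4,6,8,10$.
Its coefficients are analytic in $p$.

At the true values, each non-constant monomial in the $z$'s is
$e^{-(2s-1)L_n}$ for some $L_n\to\infty$.
Pass to a subsequence along which the difference of any two of these
exponents $L_n$ either converges or tends to $\pm\infty$.
Group together the monomials whose differences converge,
and choose an exponent $L_{b,n}$ from each group $b=1,2,\ldots$.
Add to $p$ the deviations of the convergent differences from their limits.
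Then at the true values
\begin{equation}\label{eq:groups}
Q-\tilde Q=\sum_{b\geq1}e^{-(2s-1)L_{b,n}}\,\Psi_b(s,\omega;p_n),
\end{equation}
a finite sum in which $|L_{b,n}-L_{b',n}|\to\infty$ for $b\neq b'$.
By Lemmas \ref{lem:tame} and \ref{lem:coef}, every $\Psi_b$ with $b\geq0$
is tame, is analytic in $p$ for integers $s\geq2$,
and has Taylor coefficients in $\mathcal C$.
Those of $\Psi_0$ have the form \eqref{eq:shape}.

\emph{Step 2: Their size.}
The germs $\Psi_b(m,\omega;\cdot)$,
for all $b\geq0$, all integers $m\geq2$ and all $\omega\neq0,\pm i$,
generate an ideal $I$ in the Noetherian ring of convergent power series.
Choose finitely many of them that generate it.
Apply Proposition~\ref{prop:hir} to their non-zero real and imaginary parts,
together with the $\ell_e$.
Since $\ell_e(p_n)>0$, the map $\Pi$ is as in Lemma~\ref{lem:divide}.

Suppose $I\neq0$, and let $y^\beta$ be the monomial, among those coming from
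the generators, that divides the others.
Then $y^\beta$ divides the pullback of every element of $I$.
If a monomial is not a multiple of $y^\beta$,
its coefficient in $\Psi_b\circ\Pi$ is an element of $\mathcal C$
that vanishes at the integers.
By Lemma~\ref{lem:carlson} and analytic continuation,
it vanishes for all $s\notin E$.
Put $\delta_n=y_n^\beta$, and let $H_b\in\mathcal C$ be the coefficient of
$y^\beta$ in $\Psi_b\circ\Pi$. Lemma~\ref{lem:divide} gives
\begin{equation}\label{eq:limit}
\Psi_b(s,\omega;p_n)=\delta_n\bigl(H_b(s,\omega)+o(1)\bigr),
\end{equation}
locally uniformly off $E$.
By the choice of $\beta$, \emph{the $H_b$ are not all zero}.

If $I=0$, the same argument gives \eqref{eq:limit} with $\delta_n=0$.
But if $\delta_n=0$ for some large $n$,
then at the true values $F/\tilde F=e^J$ near $s=2$,
and hence throughout the region of Lemma~\ref{lem:zeros}.
That region accounts for every $\lambda\geq0$,
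so $M_n$ and $\tilde M_n$ would be isospectral.
Thus $I\neq0$, and $\delta_n>0$ for large $n$.
We will get a contradiction by showing that all the $H_b$ vanish.

\emph{Step 3: $H_0$ vanishes.}
From now on all variables have their true values. Put
\[
u_n=\delta_n^{-1}\log(Q/\tilde Q),\qquad
f_n=\delta_n^{-1}\frac{d^5}{ds^5}\log(F/\tilde F)
=\frac{d^5}{ds^5}\bigl(\delta_n^{-1}\Psi_0+u_n\bigr).
\]
The low eigenvalues agree, so by Lemma~\ref{lem:zeros}
the $f_n$ extend holomorphically to disks about $\half$
whose radii tend to infinity, and are odd in $s-\half$.
For $\re s>\half$, off $E$, we have $Q,\tilde Q\to1$,
and $u_n\to0$ locally uniformly by \eqref{eq:groups} and \eqref{eq:limit}.

Take a small disk $\mathcal B$ centered on $\re s=\half$
such that neither its closure nor the image of its closure under $s\mapsto1-s$
meets $E$ or the real axis.
We shrink $\mathcal B$ as needed.
Write $\sigma=\re s-\half$.
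On the right half of $\mathcal B$ all $|z_j|\leq1$.
So there $Q$ and $\tilde Q$ are bounded, and $|Q-\tilde Q|\leq C\delta_n$.
By Lemma~\ref{lem:zeros} they have no zeros for $\sigma>0$.
Harnack's inequality for the positive harmonic function $\log(C/|Q|)$
gives $|Q|\geq e^{-C/\sigma}$, and likewise for $\tilde Q$.
Since $u_n'=\delta_n^{-1}(Q/\tilde Q-1)'\,\tilde Q/Q$,
Cauchy's estimates on disks of radius comparable to $\sigma$
give $|u_n^{(5)}|\leq e^{C/\sigma}$.
With \eqref{eq:limit} and oddness, we get
$|f_n|\leq e^{C/|\sigma|}$ on both halves of $\mathcal B$.
By Proposition~\ref{prop:lev}, the $f_n$ are uniformly bounded near its center.

So the $f_n$ are locally bounded off a discrete subset of the plane,
and hence everywhere, by the maximum principle.
By Vitali's theorem they converge to an odd entire function,
which extends the fifth derivative of $H_0(s,e^{i\pi s})$.
By Lemma~\ref{lem:liouville}, $H_0(s,e^{i\pi s})$ is a polynomial of degree at
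most $4$. It vanishes at $2,4,6,8,10$, so it is zero.
By Lemma~\ref{lem:carlson}, $H_0=0$.

\emph{Step 4: The other $H_b$ vanish.}
For large $n$, the functions $F/\tilde F$, $F_0$ and $\tilde F_0$ are
holomorphic and zero-free on $\mathcal B$,
so $u_n$ extends holomorphically to $\mathcal B$.
Its fifth derivative is uniformly bounded, and it tends to $0$ on the right
half.
So it tends to $0$ locally uniformly on $\mathcal B$.
On the vertical diameter $s=\half+iv$ the function $\tilde Q$ is bounded, so
$(Q-\tilde Q)/\delta_n=\tilde Q\,(e^{\delta_nu_n}-1)/\delta_n\to0$.
That is,
\[
\sum_{b\geq1}e^{-2ivL_{b,n}}H_b(s,e^{i\pi s})\to0
\]
uniformly for $v$ in an interval.
Multiply by $e^{2ivL_{b,n}}$ and integrate over any subinterval.
By the Riemann--Lebesgue lemma only the $b$th term survives.
So $H_b(s,e^{i\pi s})$ vanishes on the interval, and therefore identically.
By Lemma~\ref{lem:carlson}, $H_b=0$.

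This contradiction proves the first conclusion of the theorem.
The rest follows from \cite[Theorem 1]{dr}.
\proofend

\section{Implications}

As explained in \cite{dr}, the data of Theorem~\ref{th:main} determine
the representation of $\mathrm{Isom}(H^2)$ on functions on the frame bundle,
and with it the spectra of all natural operators.

\begin{corollary}[Representation-equivalence]
Compact hyperbolic $2$-orbifolds of area at most $A$
with the same eigenvalues in $[0,\Lambda(A)]$
are representation-equivalent and strongly isospectral.
\qed
\end{corollary}

If one orbifold is fixed, nothing need be assumed about the other.

\begin{corollary}[Arbitrary competitors]
For each compact hyperbolic $2$-orbifold $M$ there is a $\Lambda_M$
such that every compact hyperbolic $2$-orbifold
with the same eigenvalues as $M$ in $[0,\Lambda_M]$
is representation-equivalent to $M$.
\end{corollary}

\proofstart
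It is enough to bound the area in terms of the low eigenvalues.
Let $\lambda_*$ be the first Dirichlet eigenvalue of the unit disk in $H^2$.
Extend its positive eigenfunction by zero, and smooth it by a radial
convolution.
We get a radial $\varphi\geq0$ of compact support with
$(\lambda_*-\Delta)\varphi\geq0$.
The kernel $\varphi*(\lambda_*+1-\Delta)\varphi$ is non-negative,
and positive on the diagonal.
Its trace on an orbifold is therefore at least a constant times the area.
That trace is $\sum(\lambda_*+1-\lambda_j)\hat\varphi(\lambda_j)^2$,
where the Selberg transform $\hat\varphi$ is real and bounded.
So the area is at most $C\,\#\{j:\lambda_j\leq\lambda_*+1\}$.
\proofend

\noindent{\bf Completion of the proof of Theorem \ref{th:count}.}
The lower bound was proved in Section~\ref{sec:ex}.
For the upper bound, take a surface of genus $g$ and systole at least
$\varepsilon$. The Selberg trace formula gives
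\[
\sum_je^{-\lambda_j}\leq Cg+C\sum_\gamma\sum_{k\geq1}
\frac{\ell(\gamma)\,e^{-k^2\ell(\gamma)^2/4}}{\sinh(k\ell(\gamma)/2)},
\]
where $\gamma$ runs over primitive closed geodesics.
At most $3g-3$ of these have length at most $2\operatorname{arcsinh}1$,
and each contributes $O(\log(1/\varepsilon))$.
Apart from their iterates, there are at most $(g-1)e^{L+6}$ closed geodesics
of length at most $L$ \cite[Lemma 6.6.4]{buser}, and these contribute $O(g)$.
So fewer than $C_g\log(1/\varepsilon)-1$ eigenvalues lie in
$[0,\Lambda(4\pi(g-1))]$, for a suitable $C_g$.
If two such surfaces share their first
$\lfloor C_g\log(1/\varepsilon)\rfloor$ eigenvalues,
they agree on this whole interval, and Theorem~\ref{th:main} applies.
\proofend

\section{Larger areas}

Like the proof of Buser and Courtois, ours is not effective:
it gives no numerical value for $\Lambda(A)$,
and says nothing about its growth.
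The pairs in Section~\ref{sec:ex} show that $\Lambda(A)\geq0.9$
once $A\geq4\pi$.
We do not know whether $\Lambda(A)$ must tend to infinity with $A$,
or whether a single cutoff serves for all compact hyperbolic $2$-orbifolds.

\end{document}
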